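\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\bv}{\mathbf v}
\newcommand{\bu}{\mathbf u}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\gh}{g_{\rm hyp}}
\newcommand{\gn}{g_{\rm neck}}
\newcommand{\gov}{g_{\rm OV}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Closing complex hyperbolic cusps with smooth Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

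\begin{document}

\begin{abstract}
Let $X$ be a complex hyperbolic manifold of finite volume and complex dimension $n\ge3$, with unipotent cusps. We fill the cusps of $X$ so as to obtain smooth closed Einstein manifolds which converge to $X$. This is a complex hyperbolic counterpart of the Dehn filling theorems of Thurston and Anderson. The metrics have generic holonomy. They are built from a new Einstein metric with Heisenberg symmetry, which joins the cusp to a family of Ooguri--Vafa metrics.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a noncompact quotient of the ball $\mathbb B^n$ by a torsion-free lattice, and let $\gh$ be its complex hyperbolic metric, with $\Ric=-(2n+2)\gh$. We assume that the cusps are \emph{unipotent}, meaning that parabolic elements have no rotational part. This holds after a finite cover \cite{Hum}. Each cusp is then a punctured disc bundle over an abelian variety $D=\C^{n-1}/\mathcal L$, and adding the zero sections gives the toroidal compactification $\overline X$.

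A real hyperbolic manifold with toral cusps is a limit of closed Einstein manifolds, obtained by making a long closed geodesic of each cusp bound a disc. This is due to Thurston in dimension three, and to Anderson \cite{And} and Bamler \cite{Bam} in general. The complex analogue is discussed by Biquard and Guenancia \cite{BG}, following a question of Kapovich. For smooth fillings it reads as follows.

\begin{question*}
Can the cusps of $X$ be filled so as to produce smooth closed Einstein manifolds which converge to $(X,\gh)$?
\end{question*}

The cross-section of a cusp is now a Heisenberg nilmanifold. Collapsing its central circle gives the single manifold $\overline X$, with no parameter to send to infinity. Hummel and Schroeder \cite{HS} put metrics of nonpositive curvature on $\overline X$ when the cusps are large, but Di Cerbo and Golla \cite{DG} found surfaces for which $\overline X$ has no Einstein metric.

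The Einstein approximations in the literature are singular. It is proved in \cite{BG} that $\gh$ is the limit of K\"ahler--Einstein metrics on $\overline X$ with cone angle tending to zero, and smooth filling is regarded there as impossible. Lee, Li and Liu \cite{LLL} fill certain complete K\"ahler--Einstein surfaces by singular ones. The smooth K\"ahler--Einstein surfaces of Fu, Hein and Jiang \cite{FHJ} do develop a cusp, but their limit is only asymptotically complex hyperbolic. We answer the question positively in every complex dimension $n\ge3$.

\medskip
{\bf The fillings.}

\noindent
A \emph{slope} is a primitive vector $\bv\in\mathcal L$. It determines a solid torus $\mathbb D^2\times T^{2n-3}$ with boundary $D$. The circle bundle over $D$ does not extend to this solid torus: the contraction of its Euler class with $\bv$ is $d$ times a primitive class, for some $d\ge1$. It does extend to the complement of $d$ parallel tori $T^{2n-4}$ in the core. We add these tori as fixed points of the circle action, with the Hopf map $\R^4\to\R^3$ as transverse model, and call them \emph{monopoles}. Doing this in every cusp gives a smooth closed manifold $M(\bv_1,\dots,\bv_N)$.

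A slope is called \emph{$\delta$-generic} if $|\bv\wedge\bu|\ge|\bv|^\delta$ for every $\bu\in\mathcal L\setminus\R\bv$.

\begin{bigthm}\label{thmA}
Let $X$ be as above, with $n\ge3$, and fix $\delta>0$ and $C_0\ge1$. There is $R$ such that, for all $\delta$-generic slopes with $R\le|\bv_i|\le C_0|\bv_j|$ for all $i,j$, the manifold $M(\bv_1,\dots,\bv_N)$ carries a smooth metric $g$ with
\[\Ric(g)=-(2n+2)\,g .\]
Its holonomy group is $SO(2n)$. As the slopes tend to infinity, these metrics converge to $\gh$ in $C^\infty_{\rm loc}(X)$, and their volumes converge to that of $X$.
\end{bigthm}

Most slopes are generic. Put $k=2n-2$ and $\delta=k^{-2}$. A nongeneric slope of length at most $R$ lies in a plane defined by an integral bivector of norm at most $R^\delta$. There are $O(R^{1/2})$ such planes, hence $O(R^{5/2})=o(R^k)$ such slopes. This gives:

\begin{bigcor}
Every complex hyperbolic manifold of finite volume and complex dimension at least three, with unipotent cusps, is a pointed $C^\infty$ limit of closed Einstein manifolds.
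\end{bigcor}

Some comments on the statement.
\begin{enumerate}[label=$(\roman*)$]
\item The fundamental group of the filling is the quotient of $\pi_1(\overline X)$ by the normal closure of the slopes.
\item Unlike the metrics of \cite{And,FP}, ours have unbounded curvature in the limit. A Taub--NUT space times $\R^{2n-4}$ bubbles off along each monopole.
\item We do not claim that the hypotheses on the slopes are necessary. The condition $n\ge3$ is used for the existence of generic slopes, and to make the gluing error in the thick part of $X$ negligible.
\end{enumerate}

\medskip
{\bf Strategy of the proof.}

In \S\ref{s:neck} we construct a Heisenberg invariant Einstein metric, the \emph{neck}, which is complex hyperbolic at one end and semi-flat at the other. Its equations form a Toda system which turns out to be a monotone operator. This gives existence, and also the nondegeneracy proved in \S\ref{s:nondeg}. In \S\ref{s:glue} we cap off the semi-flat end with the metric of Ooguri and Vafa \cite{OV}, which Gross and Wilson \cite{GW} used to resolve semi-flat metrics on K3 surfaces.

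The linearized operator is inverted in \S\ref{s:lin}, modulo one obstruction for each monopole. Obstructions of this kind go back to Biquard \cite{Biq}; see also \cite{BK,Ozu}. Ours vanish to first order. In \S\ref{s:force} we compute them to second order and find the gradient of an explicit function of the positions of the monopoles, with a nondegenerate minimum at equal spacing. A degree argument then concludes the proof in \S\ref{s:proof}.

\section{The Einstein neck}\label{s:neck}

\subsection{Setup}
Put $m=n-2\ge1$, $\Lambda=2n+2$ and $E(g)=\Ric(g)+\Lambda g$. With the conventions of \cite{Bes}, set
\[Gh=h-\tfrac12(\tr h)g,\qquad B=\delta G,\qquad P=2B\delta^*=\nabla^*\nabla-\Ric ,\]
\[L=2(dE+\delta^*B)=\Delta_L+2\Lambda,\qquad Q(h)=\int\la Lh,h\ra .\]
The Bianchi identity is $BE=0$. For an Einstein metric it gives $BL=PB$. On functions, $\Delta=\dv\nabla$.

Let $H$ be the Heisenberg group, with coordinates $(z,\tau,y,\vp)\in\R^2\times\C^m\times\R$ and left-invariant forms $dz$, $d\tau$, $dy$ and
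\[\eta=d\vp+z\,d\tau+\alpha,\qquad\alpha=\tfrac12\operatorname{Im}(\bar y\cdot dy).\]
Left translations are generated by the translations $T_t$ in $\tau$ and $\Phi_t$ in $\vp$, the Heisenberg translations in $(y,\vp)$, and $Z_t:(z,\vp)\mapsto(z+t,\vp-t\tau)$. We write $H_0$ for the normal subgroup $\{z=0\}$. We consider metrics
\begin{equation}\label{ansatz}
dr^2+a^2dz^2+b^2d\tau^2+c^2\eta^2+f^2|dy|^2
\end{equation}
with coefficients depending on $r$. The choice $a=b=f=e^r$, $c=2e^{2r}$ is $\gh$, with the cusp at $r=-\infty$.

\subsection{A monotone Toda system}

\begin{prop}\label{p:neck}
There is a metric $\gn$ of the form \eqref{ansatz} on $(0,\infty)\times H$ with $E(\gn)=0$ and the following asymptotics.
\begin{enumerate}[label=(\roman*)]
\item As $r\to\infty$, $\gn=\Psi^*\gh+O(e^{-2nr})$ with all derivatives, for some diagonal automorphism $\Psi$ of $H$.
\item As $r\to0$, $\rho=b/a$ tends to $0$, and the coefficients of $\gn$ are those of
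\[V_0(d\rho^2+\rho^2d\tau^2+dz^2)+V_0^{-1}\eta^2+f_0^2|dy|^2,\qquad V_0=\log(\rho_*/\rho),\]
up to factors $1+O(\rho^2|\log\rho|^C)$, with all $\rho\partial_\rho$-derivatives. Here $\rho_*$ and $f_0$ are positive constants.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf Step 1. The equations.} Put $\kappa=c/(2ab)$, $\nu=c/(2f^2)$ and $J=abcf^{2m}$. The Ricci tensor is diagonal, and the tangential Einstein equations are
\[\Delta\log a=\Delta\log b=\Lambda-2\kappa^2,\quad\Delta\log f=\Lambda-2\nu^2,\quad\Delta\log c=\Lambda+2\kappa^2+2m\nu^2 .\]
We use the harmonic function $t=\log(b/a)+\text{const}$ as variable. Then $dr=e^{Y_0}dt$, where $e^{Y_0}$ is a constant multiple of $J$. With $Y_1=Y_0+\log\kappa$ and $Y_2=Y_0+\log\nu$, the remaining tangential equations become
\begin{equation}\label{toda}
\ddot Y=\mathsf C\,e^{2Y},\qquad
\mathsf C=\begin{pmatrix}(2n-1)\Lambda&-2&-2m\\(2n-2)\Lambda&4&0\\(2n-2)\Lambda&0&4\end{pmatrix},
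\end{equation}
where exponentials and products of vectors are taken componentwise. Let $\mathsf D=\operatorname{diag}((n-1)\Lambda,1,m)$. The off-diagonal part of $\mathsf{DC}$ is antisymmetric. Writing $u=\mathsf Cu'$, we get
\begin{equation}\label{mono}
\la\mathsf{DC}^{-1}u,u\ra\ge c_0|u|^2,\qquad c_0>0 .
\end{equation}

{\bf Step 2. Existence.} Choose a smooth $\bar Y$ on $(-\infty,0)$ with
\[\bar Y=-\log(2n|t|)\,(1,1,1)\ \text{ for }t\ge-1,\qquad\bar Y=\big(t+\tfrac12\log|t|,\,-\log|2t|,\,t\big)\ \text{ for }t\le-2 .\]
It solves \eqref{toda} exactly near $0$, and up to an exponentially small error near $-\infty$. For $u=Y-\bar Y$ the system reads
\[-\mathsf{DC}^{-1}\ddot u+\mathsf D\,e^{2\bar Y}(e^{2u}-1)=F,\]
where $F$ vanishes near $0$ and decays exponentially. Consider it on $[-T,-1/T]$ with $\dot u(-T)=0$ and $u(-1/T)=0$. Pair it with $u$, and use \eqref{mono}, $(e^{2u_i}-1)u_i\ge0$ and $|u(t)|\le|t|^{1/2}\|\dot u\|_{L^2}$. This bounds $\|\dot u\|_{L^2}$ independently of $T$, also when $F$ and the nonlinear term are multiplied by a number in $[0,1]$. The Leray--Schauder theorem gives a solution. Letting $T\to\infty$, we obtain a solution on $(-\infty,0)$ with $\dot u\in L^2$ and $|u|\le C|t|^{1/2}$.

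{\bf Step 3. Asymptotics.} Near $0$ we have $t^2\ddot u=\mathsf C(e^{2u}-1)/4n^2$, which is autonomous in $\log|t|$. The eigenvalues of $\mathsf C$ are $4$, $\Lambda$ and $4n^2$, so the indicial roots are real and lie outside $[0,1]$. As $u\to0$, the stable manifold theorem gives $u=O(|t|)$ with all $t\partial_t$-derivatives.

Near $-\infty$, both $e^{2Y_0}$ and $e^{2Y_2}$ decay exponentially, hence so do the second derivatives of $Y_2$ and $Y_0+\frac12Y_1$. Since $\dot u\in L^2$, these two functions equal $t+\text{const}$ up to exponentially small terms. The function $Y_1$ is convex and $\dot Y_1\to0$, so $e^{2Y_1}\to0$. Integrating its equation shows that $\dot Y_1^2-4e^{2Y_1}$ is exponentially small. As $|Y_1|\le C|t|^{1/2}$, we get $e^{-Y_1}=2(t_*-t)$ up to an exponentially small term. Substituting back, all these errors are $O(e^{2t}|t|^C)$.

Set $V_0=t_*-t$, and let $\rho$ be the multiple of $e^t$ for which $e^{Y_0}\sim\rho V_0^{1/2}$. The four coefficients are determined by $\kappa$, $\nu$, $b/a=\rho$ and $J=\text{const}\cdot e^{Y_0}$. One finds that $ab$ is asymptotic to a multiple of $\rho V_0$, and we choose the constant so that $ab\sim\rho V_0$. This gives (i) and (ii).

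By the Bianchi identity, $J^2E(\partial_r,\partial_r)$ is constant. It tends to $0$ as $r\to0$ by (ii), because the four-dimensional Gibbons--Hawking metric with potential $V_0$ is Ricci-flat. Hence $E(\gn)=0$.
\end{proof}

\section{Nondegeneracy of the neck}\label{s:nondeg}

In this section tensors are $H$-invariant, and integrals are taken for $J\,dr$. Fix a cutoff function $\chi(r)$, equal to $1$ near $0$ and to $0$ for large $r$, and put
\begin{equation}\label{gauge}
\zeta=\chi\,dz,\qquad\xi=P\zeta,\qquad q(h)=\frac{\la Bh,\xi\ra}{\|\xi\|^2},\qquad\widetilde Lh=Lh-2q(h)\,\delta^*\xi .
\end{equation}
Near $r=0$ we have $\xi=2\Lambda\,dz$, since $z$ is harmonic. The rank one term is a modification of the Bianchi gauge. It will make the total force on the monopoles vanish.

\begin{prop}\label{p:nondeg}
If $h\in H^1$ and $\widetilde Lh=0$, then $h=0$.
\end{prop}

\begin{proof}
Write $h$ in the orthonormal frame given by \eqref{ansatz}. The assumption implies $\dot h\in L^2(dt)$, and $|h|=o(|t|^{1/2})$ at both ends. So there are compactly supported cutoffs $\chi_i\to1$ with $\|\,|d\chi_i|\,h\|\to0$.

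The neck is invariant under $U(m)$ and under the involutions $(z,\tau)\mapsto(-z,-\tau)$ and $(\tau,y,\vp)\mapsto(-\tau,\bar y,-\vp)$. The fixed tensors are the diagonal ones, $(h_r,h_z,h_\tau,h_\vp,h_y)$, and $q$ vanishes on them. We may treat them and their orthogonal complement separately.

{\bf Step 1. Diagonal tensors.} We first note that a radial $1$-form $W\in L^2$ with $PW=0$ vanishes. Indeed $W=d\psi$ with $\psi=\dv W/2\Lambda$, and $\ddot\psi=2\Lambda e^{2Y_0}\psi$, $\dot\psi\in L^2(dt)$. So $\dot\psi\to0$ at $-\infty$. If $\psi\not\equiv0$, then $|\psi|$ increases and $|\dot\psi|\ge c/|t|$ near $0$, a contradiction.

Applied to $W=Bh$, this shows that $h$ is an infinitesimal Einstein deformation. Let $t'=\frac12(h_\tau-h_z)$, $Y'$ and $\gamma$ be the variations of $t$, of $Y$ and of the constant $\log(Je^{-Y_0})$. Then $\dot t'-\gamma$ and the $Y_i'+\gamma$ are linear combinations of the components of $h$. The variation of $Y$ at fixed $t$ is $u=Y'-t'\dot Y$, and it solves
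\[\mathsf{DC}^{-1}\ddot u=2\mathsf De^{2Y}u .\]
Near $-\infty$ we have $\dot u\in L^2$. Near $0$ we have $t'=\gamma t+o(|t|^{3/2})$ and $\dot Y_i=-1/t+O(1)$. Hence $u=o(|t|^{1/2})$, and $\dot u=o(|t|^{-1/2})$ by the equation. We may therefore pair the equation with $u$ and integrate by parts, the boundary terms tending to $0$ along a sequence. By \eqref{mono}, $u=0$.

It follows that $h$ is the Lie derivative of $\gn$ along $t'\partial_t$ plus a constant tensor $\alpha_0(0,1,1,2,1)$. By Proposition~\ref{p:neck}(ii), $h_r-h_\tau=2\dot t'-\alpha_0$ up to an exponentially small term near $-\infty$. On the other hand $|\nabla h|\ge|\partial_r\log b|\,|h_r-h_\tau|$, so $h_r-h_\tau\in L^2(dt)$ there. Thus $\alpha_0=0$, and $h=\delta^*W$ with $W$ radial and $PW=0$. Then $W=d\tr h/2\Lambda$ is in $L^2$, so $h=0$.

{\bf Step 2. The complement.} Now $h$ is traceless and tangent at $s=0$ to a path
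\[dr^2+c^2(\eta+s\,\mathsf n+sN_\vp\,dr)^2+\mathsf G_s(dx+sN\,dr,\,dx+sN\,dr),\]
where $x=(z,\tau,y)$, $\mathsf n(r)$ is a covector, $N(r)$ is a vector, and $\mathsf G_s=\mathsf G\exp(sA)$ with $A(r)$ symmetric and traceless. Take first $h$ of compact support. Then $\frac12Q(h)-\|Bh\|^2$ is minus the Hessian of the Einstein--Hilbert action. The volume form does not change along the path, so this quantity is
\[\frac{d^2}{ds^2}\Big|_{s=0}\int\big(|\mathrm{II}|^2-\Scal_{\rm slice}\big)J\,dr .\]
Put $\omega=d\eta$. Up to a term independent of $s$, the bracket equals
\[\tfrac14|\mathsf G_s^{-1}\partial_r\mathsf G_s|^2+\tfrac12c^2s^2|\partial_r\mathsf n-\omega(N,\cdot)|_{\mathsf G_s}^2+\tfrac12c^2|\omega|^2_{\mathsf G_s}.\]
The last term is a positive combination of exponentials in $s$. The first is the energy density of a curve in a symmetric space of nonpositive curvature, varied along geodesics. Therefore
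\[Q(h)\ge2\|Bh\|^2+\int\big(|\nabla_rA|^2+2c^2|\partial_r\mathsf n-\omega(N,\cdot)|^2\big)J\,dr .\]
Apply this to $\chi_ih$, where $h$ is our solution and $q=q(h)$. Since $Q(\chi_ih)\to2q^2\|\xi\|^2$, we find that $Bh=q\xi$ and that the integrand vanishes. So $|A|$ is constant, hence zero. As $\omega$ is nondegenerate, the relation $\partial_r\mathsf n=\omega(N,\cdot)$ says that $h$ is a Lie derivative along an invariant vector field tangent to the slices.

Near $r=0$, $|\delta^*\zeta|$ is comparable to $\rho^{-1}V_0^{-2}$, so $\delta^*\zeta$ is in $L^2$ but not in $H^1$. Write $h-2q\delta^*\zeta=\delta^*S$ with $S=\sum S_i(r)e_i$, where $(e_i)$ is the left-invariant basis dual to our forms. This tensor is in $L^2$ and divergence-free. So each $S_i$ is a critical point, of finite energy, of
\[\int\big(\tfrac12|e_i|^2(\partial_rS_i)^2+|\delta^*e_i|^2S_i^2\big)J\,dr .\]
Since $|e_i|^2\le C|t|$ near $-\infty$, the integral $\int dt/|e_i|^2$ diverges there. For the central direction, $|e_i|^2\dot S_i$ is constant, hence zero. For the other directions we integrate by parts. The boundary term vanishes at $r=0$ by the same divergence, and at $r=\infty$ because $|\delta^*e_i|\ge c_0|e_i|$ there. Thus $\delta^*S=0$ and $h=2q\delta^*\zeta$. As $h\in H^1$, we get $h=0$.
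\end{proof}

\section{Gluing with the Ooguri--Vafa metric}\label{s:glue}

We describe the construction in one cusp. We may assume $\delta\le1/8$.

\subsection{The lattice}
Rotate $\bv$ to the $\tau$-axis, apply a Heisenberg dilation and $\Psi^{-1}$, and conjugate by some $Z_t$. The cusp becomes $(-\infty,r_\ep]\times\Gamma\backslash H$ with the metric $\Psi^*\gh$, where $T_{2\pi}\in\Gamma$ is a lift of $\bv$ and the centre of $\Gamma$ is generated by $\Phi_{2\pi\ep}$. Here $\ep\asymp|\bv|^{-2}$ and $e^{r_\ep}\asymp\ep^{-1/2}$.

Taking commutators with $T_{2\pi}$ gives $z(\Gamma)=d\ep\Z$, and $d$ is bounded in terms of the cusp. For a fixed left-invariant metric, $\Gamma\backslash H$ has diameter $O(\sqrt\ep)$ and volume $\asymp\ep^n$. The group $\Gamma_0=\Gamma\cap H_0$ is a lattice in $H_0$.

\begin{lem}\label{l:char}
Every nontrivial character $e^{i(j\tau+k\cdot y)}$ of $H_0$ which is trivial on $\Gamma_0$ satisfies $j^2+|k|^2\ge c\,\ep^{-\delta}$.
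\end{lem}

\begin{proof}
Extend it to a character of the torus $D$. In the original coordinates, its frequency is the symplectic dual of a vector $\bu\notin\R\bv$ in a fixed multiple of $\mathcal L$. Up to bounded factors, $|j|/|\bv|$ is the size of the component of $\bu$ along $i\bv$, and $|k|/|\bv|$ is that of its component orthogonal to $\C\bv$. So $j^2+|k|^2\asymp|\bv\wedge\bu|^2$.
\end{proof}

The numbers $\ep$ of the different cusps are comparable. We write $A\lesssim A'$, or $A=O^*(A')$, if $|A|\le C|\log\ep|^CA'$. All constants are uniform in the slopes and in the parameter $x$ below.

\subsection{The core}
Let $x\in\R^d$ satisfy $\sum x_a=0$ and $|x|\le1/4$. View $(\rho,\tau,z)$ as cylindrical coordinates on $\R^3$. Let $p_a$ be the point of the axis at height $z_a=\ep(a-\frac12+x_a)$, modulo $d\ep$. With $K_0$ the Bessel function, put
\begin{equation}\label{V}
V=V_0+\sum_{a=1}^dV_a,\qquad V_a=\frac1d\sum_{0\ne k\in\frac{2\pi}d\Z}K_0(|k|\rho/\ep)\,e^{ik(z-z_a)/\ep}.
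\end{equation}
Then $\Delta V=-2\pi\ep\sum\delta_{p_a}$, and $V-V_0=O(e^{-c\rho/\ep})$ for $\rho\ge\ep$. Let $s$ be the Euclidean distance to the nearest $p_a$, and $V_*=\log(\rho_*/\ep)$. For $\rho\le\ep$ we have
\[V=V_*+\frac\ep{2s}+O(1),\qquad|dV|\le C\ep/s^2 .\]

Define $\mathsf z$ by $\mathsf z_z=-\rho V_\rho$, $\mathsf z_\rho=\rho V_z$, and $\mathsf z-z\to0$ as $\rho\to\infty$. Then $\eta_\ep=d\vp+\mathsf z\,d\tau$ satisfies $d\eta_\ep=*dV$. On the axis, $\mathsf z$ is a step function with jumps $\ep$, and $\mathsf z-z$ has mean zero. Because $\sum x_a=0$, its values lie in $\ep\Z$. So with $\vp\in\R/2\pi\ep\Z$, the Gibbons--Hawking metric $Vg_{\R^3}+V^{-1}\eta_\ep^2$ extends smoothly over the axis, with one fixed point of $K=\partial_\vp$ over each pole. We obtain a simply connected four-manifold $\mathcal O$, defined over a fixed range of small $\rho$. It is hyperk\"ahler, with self-dual forms
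\[\omega_i=\eta_\ep\wedge dx^i-V{*dx^i},\]
where the $x^i$ are Cartesian coordinates and $x^3=z$. On $\mathcal O\times\C^m$ we put
\[\gov=Vg_{\R^3}+V^{-1}(\eta_\ep+\alpha)^2+f_0^2|dy|^2 .\]
The groups $H_0$ and $U(m)$ and the map $Z_{d\ep}$ act by isometries. The group $\Gamma$ acts through $\Gamma/\la T_{2\pi},\Phi_{2\pi\ep}\ra\simeq\Z^{2n-3}$, which is a lattice of translations in $(z,y)$. The quotient is the smooth filling described in the introduction. We call it the \emph{core}.

The projection to $\C^m$ is a Riemannian submersion with totally geodesic fibres and curvature $d\alpha\otimes K$. For such a twisted product of $\C^m$ with any $K$-invariant metric on $\mathcal O$, O'Neill's formulas give
\begin{equation}\label{oneill}
\Ric=\Ric_{\mathcal O}+(\text{an algebraic expression, quadratic in }K).
\end{equation}

\subsection{The gluing}
Let $\rho_0=\ep|\log\ep|^2$. Interpolating with a cutoff between $\gov$ and $\gn$ on $\{\rho_0\le\rho\le2\rho_0\}$ gives a complete manifold $(\mathcal N,g_0)$. Interpolating between $\gn$ and $\Psi^*\gh$ on $\{r_\ep-1\le r\le r_\ep\}$, in every cusp, gives the closed manifold $(M,g_0)$.

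Let $\ell$ be a smooth positive function, equal to $(\rho^2+\ep^2)^{1/2}$ for small $\rho$ and constant outside a fixed neighbourhood of the cores. Then $|\nabla^j\mathrm{Rm}|\lesssim\ell^{-2-j}$. By Proposition~\ref{p:neck} and \eqref{oneill}, $E(g_0)=E_{\rm core}+E_{\rm thick}$, with supports in $\{\rho\le2\rho_0\}$ and $\{r_\ep-1\le r\le r_\ep\}$, and
\begin{equation}\label{error}
\ell^j|\nabla^jE_{\rm core}|\lesssim1,\qquad|\nabla^jE_{\rm thick}|\lesssim\ep^n .
\end{equation}

We define $\zeta,\xi,q$ and $\widetilde L$ for $g_0$ by \eqref{gauge}, with $\chi$ supported in small $\rho$ and one rank one term for each cusp. On $\{\rho\le2\rho_0\}$ we have $\ell^j|\nabla^j\xi|\lesssim1$. Elsewhere $\xi$ is the form of \S\ref{s:nondeg}. Finally, fix a bump function $\chi_0\ge0$ equal to $1$ near $0$, and set
\[\Xi_a=\ep^{-1}\chi_0\big(V_*|\cdot-\,p_a|/\ep\big)\,\nabla^2z .\]
These tensors will span the obstruction space.

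\section{Uniform estimates for the linearized operator}\label{s:lin}

We will fix a small $\rho_1$, independent of $\ep$. For functions supported in $\{\rho\le2\rho_1\}$ we have the Hardy inequality
\begin{equation}\label{hardy}
\int\big(\ell^{-2}|\log\ell|^{-3}+|\nabla\log V|^2\big)u^2\le C\int|\nabla'u|^2 ,
\end{equation}
where $\nabla'$ is the derivative along the fibres $\mathcal O$. The second term comes from $-\Delta\log V=|\nabla\log V|^2$. The first comes from the logarithmic Hardy inequality in $\R^2$, together with the usual one in $\R^3$ near the $p_a$. In particular $\|h/\ell\|\lesssim\|h\|_{H^1}$ on $M$ and $\mathcal N$.

\subsection{Anti-self-dual forms}
A $K$-invariant anti-self-dual form on $\mathcal O/Z_{d\ep}$ can be written $\theta(F)=\eta_\ep\wedge F+V{*F}$, for a $1$-form $F$ on $\R^2\times\R/d\ep\Z$. Put $A=d\log V$. With Euclidean norms on the right,
\begin{equation}\label{3d}
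\|d\theta\|^2=2\pi\ep\big(\|dF\|^2+\|\dv F+2A\cdot F\|^2\big),\qquad\|\nabla\theta\|^2\le C\ep\big(\|\nabla F\|^2+\|\,|A|F\|^2\big).
\end{equation}
So $\theta(d(U/V))$ is closed when $U$ is harmonic with at most simple poles at the $p_a$. Put $\theta_0=\theta(d(1/V))=-dK^\flat$. We identify traceless symmetric tensors on $\mathcal O$ with $\Lambda^-\otimes\Lambda^+$. As $z$ is a moment map for $K$, its Hessian is a constant multiple of $\theta_0\otimes\omega_3$.

\begin{lem}\label{l:asd}
Let $\rho_1$ and $\ep$ be small. If $\theta(F)$ is supported in $\{\rho\le2\rho_1\}$ and orthogonal to $\chi_0(V_*|\cdot-\,p_a|/\ep)\theta_0$ for every $a$, then $\|\nabla\theta\|\le C\|d\theta\|$.
\end{lem}

\begin{proof}
Otherwise, by \eqref{hardy} and \eqref{3d}, there is a sequence with $\rho_1,\ep\to0$, $\|\nabla F\|=1$ and $\|dF\|+\|\dv F+2A\cdot F\|\to0$. Since $\|\nabla F\|^2=\|dF\|^2+\|\dv F\|^2$, it is enough to show that $\|\,|A|F\|\to0$.

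Consider first $\{\rho\ge\ep\}$. Let $\bar F(\rho)$ be the average over $(\tau,z)$ of the Cartesian components of $F$, and let $A_0=d\log V_0$. The Poincar\'e inequality on the tori $\{\rho=\text{const}\}$ gives $\|\,|A_0|(F-\bar F)\|\le C/|\log\rho_1|$. The mean of $|F|^2$ on such a torus is at most $CV_0/\ep$, and $|A-A_0|\le Ce^{-c\rho/\ep}/(\ep V_0)$. Hence $\|\,|A-A_0|F\|\to0$.

The average of $dF(\partial_\rho,\partial_z)$ is $\partial_\rho\bar F_3$. With $\phi=\bar F_1+i\bar F_2$, the average of
\[e^{i\tau}\big(\dv F+2A_0\cdot\bar F+i\,dF(\partial_1,\partial_2)\big)\]
is $V_0^{-1}\partial_\rho(V_0\phi)$. Both averages tend to $0$ in $L^2$. Using $v=V_0$ as variable,
\[\int^{V_*}\Big|\phi_v+\frac\phi v\Big|^2dv=\int^{V_*}\Big(|\phi_v|^2+\frac{2|\phi|^2}{v^2}\Big)dv+\frac{|\phi(V_*)|^2}{V_*}.\]
Together with Hardy's inequality for $\bar F_3$, this gives
\[\|\,|A|F\|_{L^2(\rho\ge\ep)}\to0,\qquad\ep V_*^{-1}|\bar F(\ep)|^2\to0 .\]

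On $\{\rho\le\ep\}$ we have $\int|F-\bar F(\ep)|^2/s^2\le C$ and $|A|\le C\ep/(V_*s^2)$. So the region $s\ge R\ep/V_*$ contributes at most $C/R+o(1)$ to $\|\,|A|F\|$.

Finally rescale $\R^3$ by $V_*/\ep$ about $p_a$, keeping $\|\nabla F\|$ fixed. A multiple of the metric converges to Taub--NUT, with potential $V_\infty=1+1/(2s)$. By ellipticity, a subsequence of the forms converges in $H^1_{\rm loc}$ to a closed form $\theta(F_\infty)$, and $F_\infty/s\in L^2$. By \eqref{3d}, $F_\infty=d(U/V_\infty)$, where $U$ is harmonic, with at most a simple pole and sublinear growth. So $F_\infty$ is a multiple of $d(1/V_\infty)$, and it vanishes by orthogonality. Thus the region $s\le R\ep/V_*$ contributes $o(1)$ for each $R$.
\end{proof}

\subsection{Coercivity on the core}
Let $\Pi$ be the average of pullbacks over $\Gamma_0\backslash H_0$. It is the orthogonal projection onto $H_0$-invariant tensors, and it commutes with $\nabla$ and $L$. The slices have diameter $O^*(\sqrt\ep)$. So on any union of slices with $\rho\ge\ep^\delta$ and $r$ bounded,
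\begin{equation}\label{poincare}
\|h\|^2\lesssim\ep\|\nabla h\|^2\quad\text{if the $H$-average of $h$ vanishes, in particular if }\Pi h=0 .
\end{equation}

\begin{lem}\label{l:core}
Let $\rho_1$ and $\ep$ be small, and let $h$ be supported in $\{\rho\le2\rho_1\}$.
\begin{enumerate}[label=(\roman*)]
\item If $\Pi h=h$ and $h\perp\Xi_a$ for all $a$, then $Q(h)\ge c\|h\|^2_{H^1}$.
\item If $\Pi h=0$, then $\ep^{2-\delta}\|h\|^2_{H^1}\lesssim Q(h)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\gov$, write $h=\sum\theta_i\otimes\omega_i/|\omega_i|+h'$, where $h'$ consists of the trace on $\mathcal O$ and of the components with a horizontal index. Let $\nabla''$ be the horizontal derivative, defined on tensors of the fibres by Lie transport. The Weitzenb\"ock formula on the hyperk\"ahler fibres gives
\begin{equation}\label{Q0}
\begin{aligned}
Q_0(h)&:=\|\nabla'h\|^2+\|\nabla''h\|^2-2\int\la\mathring R_{\mathcal O}h,h\ra\\
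&\phantom{:}=2\sum\|d\theta_i\|^2+\|\nabla'h'\|^2+\|\nabla''h\|^2,
\end{aligned}
\end{equation}
with $d$ taken along the fibres.

The connection of $\gov$ differs from $\nabla'\oplus\nabla''$ by the O'Neill tensor. This tensor is bounded, and in vertical directions it acts only on $h'$. The curvature of $\gov$ differs from that of the fibres by bounded terms and by terms $d\alpha\otimes\nabla K$. The latter have two horizontal indices, so they always meet $h'$, and $|\nabla K|\le C|\nabla\log V|$. By \eqref{hardy}, all these terms are at most $CQ_0(h)^{1/2}\|h\|+C\|h\|^2$. Adding the difference between $g_0$ and $\gov$, we get
\begin{equation}\label{compare}
Q(h)\ge\tfrac12Q_0(h)-C\int|\log\ell|^C\big(\ell^2|\nabla h|^2+|h|^2\big).
\end{equation}

(i) Lemma~\ref{l:asd} applies to $\theta_3$ by assumption. It applies to $\theta_1$ and $\theta_2$ because they have weight $\pm1$ under $T_t$, while $\theta_0$ is invariant. So $Q_0(h)\ge c\|\nabla h\|^2$. By \eqref{hardy}, the last term of \eqref{compare} is absorbed when $\rho_1$ is small.

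(ii) Suppose first that $h$ is supported in $\{\rho\le2\ep^\delta\}$. We claim that
\begin{equation}\label{mass}
\|h\|^2\lesssim\ep^\delta Q_0(h).
\end{equation}
For $h'$ this follows from \eqref{hardy}. For the rest we use Fourier series.

If $\theta$ has weight $p\ne0$ under the central circle, then $ip\theta=\ep(d\,\iota_K\theta+\iota_Kd\theta)$. Since $\|\theta\|^2=-\int\theta\wedge\bar\theta$, Stokes' formula gives $\sum\|\theta_i\|^2\le C\ep^2\sum\|d\theta_i\|^2$.

The $K$-invariant part splits according to the characters of Lemma~\ref{l:char}. If $|k|^2\ge c\ep^{-\delta}/2$, we use the term $\|\nabla''h\|^2$. Otherwise $j^2\ge c\ep^{-\delta}/2$. Near any point, a Killing field $\partial_\tau+\text{const}\cdot K$ has norm $O^*(\ell)$ and derivative $O^*(1)$. So $|j||h|\lesssim\ell|\nabla'h|+|h|$, and the curvature term in the first line of \eqref{Q0} is absorbed. This proves \eqref{mass}.

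Applying both lines of \eqref{Q0} to $\ell h$ gives $\|\ell\nabla h\|^2\lesssim\ep^{2\delta}Q_0(h)+\|h\|^2$. Hence $Q(h)\ge\frac14Q_0(h)$ by \eqref{compare}, and
\begin{equation}\label{inner}
\|h\|^2+\|\ell\nabla h\|^2\lesssim\ep^\delta Q(h).
\end{equation}

In general take $\chi_1^2+\chi_2^2=1$, with supports in $\{\rho\le2\ep^\delta\}$ and $\{\rho\ge\ep^\delta\}$, and use the localization formula
\begin{equation}\label{ims}
Q(h)=\sum Q(\chi_ih)-\sum\int|d\chi_i|^2|h|^2 .
\end{equation}
By \eqref{poincare}, $Q(\chi_2h)\ge\frac12\|\nabla(\chi_2h)\|^2$. By \eqref{poincare} and \eqref{inner}, the last sum is $O^*(\ep^{1-4\delta})\sum Q(\chi_ih)$. Since $\ell\ge\ep$, assertion (ii) follows.
\end{proof}

\subsection{The inverse}
For $\gh$, Koiso's Bochner formula \cite[\S12.H]{Bes} gives $Q(h)\ge\int\Lambda|h|^2-\la\mathring Rh,h\ra$. The eigenvalues of $\mathring R$ are $-\Lambda$, $-2$ and $4$. Therefore
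\begin{equation}\label{koiso}
Q(h)\ge(2n-2)\|h\|^2\ge4\|h\|^2 .
\end{equation}
This holds for $g_0$ up to a small error outside the regions $\{r\le r_1\}$, where $r_1$ is large and fixed. On $M$, choose a weight $w$ with $|d\log w|\le3/2$ such that $w=1$ on $\{r\le r_1+1\}$, $w\asymp e^{-3r/2}$ along the cusps, and $w$ is a constant $\asymp\ep^{3/4}$ on the thick part. On $\mathcal N$, put $w=1$.

Let $\hat\chi(\rho)$ be a cutoff equal to $1$ for $\rho\le2\rho_1$ and to $0$ for $\rho\ge3\rho_1$. For $A\ge0$ define
\[\Theta_Ah=w\big(h+(\ep^{-A\hat\chi}-1)(1-\Pi)h\big),\qquad\|h\|_{k,A}=\ep^{-n/2}\sum_{j\le k}\|\ell^{j-1}\nabla^j\Theta_Ah\|_{L^2}.\]
Fix $k\ge2n+10$, and write $\|h\|_k=\|h\|_{k,n}$. Then
\begin{equation}\label{sobolev}
\sup\ell^j|\nabla^jh|\lesssim\|h\|_k\ \ (j<k-n),\qquad\|h\otimes h'\|_{k-2}\lesssim\|h\|_{k-2}\|h'\|_{k-2}.
\end{equation}
To see this, apply the local Sobolev inequality, with averaged norms, at the curvature scale. For invariant tensors we may average over a whole annulus, of volume $\gtrsim\ep^n\ell^2$. For noninvariant tensors in the core, balls have volume $\gtrsim\ep^{2n}$, and the factor $\ep^{-n}$ in $\Theta_n$ compensates. In the cusps, unit balls have volume $\gtrsim\ep^ne^{2nr}$, which dominates $\ep^nw^{-2}$. The product estimate follows, since a product of invariant tensors is invariant.

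\begin{prop}\label{p:inverse}
On $M$ and on $\mathcal N$, for small $\ep$ and any $e$ of finite norm, the problem
\[\widetilde Lh=e+\sum\mu_a\Xi_a,\qquad h\perp\Xi_a\ \text{ for all }a,\]
has a unique solution $(h,\mu)$, and $\|h\|_k+|\mu|\lesssim\|\ell^2e\|_{k-2,\,n+2-\delta}$.
\end{prop}

So the inverse loses at most a factor $\ep^{\delta-2}$. It loses only logarithms if $e$ is invariant on $\{\rho\le3\rho_1\}$.

\begin{proof}
We use the measure $\ep^{-n}d\mathrm{vol}$. Let $\mathcal K$ be the union of the regions $\{\rho\ge\rho_1,\ r\le r_1+1\}$. For $u\perp\Xi_a$ put
\[\mathcal E(u)^2=Q(u)-\int|d\log w|^2|u|^2+C_1\|u\|^2_{L^2(\mathcal K)} .\]
Apply \eqref{ims} to the cores, to $\mathcal K$ and to the exterior, and use Lemma~\ref{l:core} and \eqref{koiso}, noting that $9/4<4$. For $C_1$ large, $\mathcal E(u)$ controls uniformly the $H^1$ norm of $u$ outside $\{\rho\le2\rho_1\}$ and that of $\Pi u$ inside. It also controls $\ep^{1-\delta/2}\|u\|_{H^1}$ up to logarithms.

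Let $\Theta=\Theta_{n+1-\delta/2}$. We claim that every solution satisfies
\begin{equation}\label{claim}
\mathcal E(\Theta h)\le C\sup\big\{\la e,\Theta u\ra:\ \mathcal E(u)\le1,\ u\perp\Xi_a\big\}.
\end{equation}
If not, take a sequence with $\ep\to0$ and $\mathcal E(\Theta h)=1$, along which the supremum tends to $0$. In each neck, a subsequence of the $H$-averages of $h$ converges weakly to a tensor $h_\infty$ with $wh_\infty\in H^1$. We have $q(h)\to q(h_\infty)$, because $\xi$ is invariant and its $L^2$ norm does not concentrate at the core. Testing against compactly supported $H$-invariant tensors gives $\widetilde Lh_\infty=0$.

Applying \eqref{koiso} for large $r$ with the weights $\min(1,e^{-3(r-R)/2})$, and letting $R\to\infty$, shows that $h_\infty\in H^1$. By Proposition~\ref{p:nondeg}, $h_\infty=0$. Hence $q(h)\to0$, and $\|\Theta h\|_{L^2(\mathcal K)}\to0$ by Rellich's theorem and \eqref{poincare}. Now
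\[\mathcal E(\Theta h)^2=\la Lh,\Theta^2h\ra+C_1\|\Theta h\|^2_{L^2(\mathcal K)}+O^*(\ep),\]
where the last term comes from $d\hat\chi$ and is bounded by \eqref{poincare}. The right-hand side tends to $0$. This contradiction proves \eqref{claim}.

Uniqueness follows, and existence follows from the Fredholm alternative. By the properties of $\mathcal E$ and \eqref{hardy}, the claim gives $\|h\|_1\lesssim\|\ell^2e\|_{0,\,n+2-\delta}$. Pairing the equation with $\Xi_a$ bounds $\mu$. Elliptic estimates at the curvature scale bound the higher derivatives.
\end{proof}

\section{The force between the monopoles}\label{s:force}

We work on $\Omega=\{\rho\le\rho_0\}$, where $g_0=\gov$ and $\ell\lesssim\ep$. We write $\int^*$ for the integral divided by the constant $\asymp\ep^{n-1}$ for which the volume form of $\gov$ pushes down to $V\,d^3x$ on $\R^2\times\R/d\ep\Z$.

Let $c\in\R^d$ satisfy $\sum c_a=0$ and $|c|\le1$. Put
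\[U=\sum c_aV_a,\qquad\theta_c=\theta(d(U/V)).\]
Let $k_c$ be the variation of $\gov$ induced by the variation $(0,0,\theta_c)$ of $(\omega_1,\omega_2,\omega_3)$. On $\mathcal O$ it is a traceless, divergence-free, infinitesimal Ricci-flat deformation, of size $O^*(\ep^{-1})$. We cut off $U$ and $k_c$ near $\rho=\rho_0/4$. As they decay like $e^{-c\rho/\ep}$, this creates errors $O(\ep^\infty)$, which we omit. Define
\[\mathcal F(x)=\frac12\sum_{0\ne k\in\frac{2\pi}d\Z}k^{-4}\,\Big|\sum_{a=1}^de^{ik(a+x_a)}\Big|^2 .\]

\begin{prop}\label{p:force}
Let $g_1$ be a metric on $\Omega$, invariant under $H_0$ and $U(m)$, with $\ep^j|\nabla^j(g_1-\gov)|\lesssim\ep^2$ for $j\le8$. Put $\mathsf e=\ep^2+\sup|E(g_1)|$. Then
\[\int^*\la GE(g_1),k_c\ra=\frac{2\pi(n-1)\Lambda^2}d\,\ep^4\,d\mathcal F_x(c)+O^*(\ep^4\mathsf e).\]
\end{prop}

\begin{proof}
{\bf Step 1. Reduction to dimension three.} By symmetry,
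\[g_1=e^{-2m\sigma}\big(\mathsf V\gamma+\mathsf V^{-1}(\vartheta+\alpha)^2\big)+f_0^2e^{2\sigma}|dy|^2,\]
where $\gamma$ is a metric on the three-dimensional base and $\vartheta$ is a connection form. Put $\lambda=(m+1)\Lambda$ and $\beta=\mathsf V^{-2}(*d\vartheta-d\mathsf V)$. By the Kaluza--Klein formulas, the action $\int^*(\Scal+2\lambda)$ equals, up to divergences,
\[\int\Big(\Scal_\gamma-\tfrac12\mathsf V^2|\beta|^2-2m(m+1)|d\sigma|^2+\mathcal U\Big),\qquad\mathcal U=2\lambda\mathsf Ve^{-2m\sigma}-\frac m{2f_0^4}e^{-4(m+1)\sigma}.\]
Its gradient is $-GE(g_1)$. So a variation $(\mathsf V',\vartheta')$, inducing the variation $g'$ of $g_1$, satisfies
\begin{equation}\label{var}
-\int^*\la GE(g_1),g'\ra=\int\big(\mathsf V|\beta|^2+2\lambda e^{-2m\sigma}-\dv\beta\big)\mathsf V'-\la*d\beta,\vartheta'\ra ,
\end{equation}
with equality of the integrands. The Euler--Lagrange expressions also give, with $E=E(g_1)$,
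\begin{equation}\label{eqs}
\begin{aligned}
\dv\beta&=\mathsf V|\beta|^2+2\lambda e^{-2m\sigma}+O(|E|),\qquad d\beta=O(|E|),\\
\Delta\sigma&=\Lambda\mathsf Ve^{-2m\sigma}-\tfrac12f_0^{-4}e^{-4(m+1)\sigma}+O(\mathsf V|E|),\\
\Ric_\gamma&=-d\mathsf V\cdot\beta-\tfrac12\mathsf V^2\beta^2+2m(m+1)d\sigma^2-\mathcal U\gamma+O(\mathsf V|E|).
\end{aligned}
\end{equation}
Here $d\mathsf V\cdot\beta=\frac12(d\mathsf V\otimes\beta+\beta\otimes d\mathsf V)$.

{\bf Step 2. Estimates.} The metric $\hat g=\mathsf V\gamma+\mathsf V^{-1}\vartheta^2$ is smooth on $\mathcal O$. Let $\tilde z$ be the $\hat g$-harmonic function such that $\tilde z-z$ is periodic and vanishes on $\partial\Omega$. It is also $\gamma$-harmonic. The quantities $\gamma-g_{\R^3}$, $\mathsf V/V-1$, $\sigma$ and $d\tilde z-dz$ are $O^*(\ep^2)$, and each Euclidean derivative costs at most a factor $O^*(1/s)$.

The form $\beta$ represents the self-dual part of $dK^\flat$ for $\hat g$. At a fixed point, $\nabla K$ is a multiple of an orthogonal complex structure with the opposite orientation, so this self-dual part vanishes. It vanishes to second order on $\mathcal O$, by invariance. Hence $|\beta|\lesssim s$ and $|\nabla\beta|\lesssim1$.

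By \eqref{eqs}, the Euclidean divergence and curl of $\beta'=\beta-\lambda\rho\,d\rho$ are $O^*(\mathsf e)$. This form is rotation invariant and periodic. Its average over $z$ is controlled by integrating from the axis. The remainder is controlled by the $L^4$ elliptic estimate, since the Green function on nonzero frequencies in $z$ decays exponentially. As $\beta'(p_a)=0$, we obtain on $\{\rho\le\rho_0/2\}$
\begin{equation}\label{beta}
\ep^{-3/4}\|\nabla\beta'\|_{L^4}+\ep^{-1}\sup|\beta'|\lesssim\mathsf e .
\end{equation}
The function $u=\la\beta,d\tilde z\ra$ satisfies the same bound, and vanishes at the $p_a$.

{\bf Step 3. Moving the monopoles.} Take $\mathsf V'=\la dU,d\tilde z\ra$ and $\vartheta'=*(dU\wedge d\tilde z)$, and call $\mathcal A$ the value of \eqref{var}. Let $S$ be the horizontal lift to $\mathcal O$ of $(U/V)\partial_z$. For $g_1=\gov$, a direct computation gives
\[\omega'=(dU\wedge dx^2,\,-dU\wedge dx^1,\,-{*dU}),\qquad\mathcal L_S\omega=\omega'+(0,0,\theta_c).\]
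So for general $g_1$ we have $g'=\mathcal L_Sg_1-k_c+O^*(\ep V)$. The field $S$ has only simple poles, in codimension four, so the Bianchi identity removes the Lie derivative. Hence
\[\mathcal A=\int^*\la GE(g_1),k_c\ra+O^*(\ep^4\mathsf e).\]

On the other hand, $\mathsf V'=\dv(U\,d\tilde z)$ and $*\vartheta'=d(U\,d\tilde z)$. The Weitzenb\"ock formula for $\beta$ and $d\tilde z$ turns \eqref{var} into
\[\mathcal A=\int\big(\mathsf V|\beta|^2+2\lambda e^{-2m\sigma}\big)\la dU,d\tilde z\ra-2U\Ric_\gamma(\beta,d\tilde z)-2U\la\nabla\beta,\nabla d\tilde z\ra-\la dU,du\ra .\]
There are no boundary terms at the $p_a$, since $U=O(\ep/s)$. We evaluate this modulo $O^*(\ep^4\mathsf e)$. By Step 2, every term discarded below is bounded by $O^*(\ep)\,(\ep/s)^2(\mathsf e+|\nabla\beta'|)$, whose integral has that size by \eqref{beta}.
\begin{itemize}
\item The last term becomes its Euclidean version, $-2\pi\ep\sum c_au(p_a)=0$.
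\item By \eqref{eqs}, $-2\Ric_\gamma(\beta,d\tilde z)$ becomes $|\beta|^2V_z$. With the term in $\mathsf V|\beta|^2$, it gives $\lambda^2\int\rho^2\partial_z(UV)=0$.
\item Since $\int\la dU,d\tilde z\ra=0$, the term in $e^{-2m\sigma}$ gives $-4m\lambda\int U_z\sigma$.
\item We may replace $\nabla\beta$ by $\lambda(\gamma-d\tilde z^2)$. As $\tilde z$ is harmonic, the Hessian term gives $\lambda\int U\partial_z|d\tilde z|^2$.
\end{itemize}
Thus $\mathcal A=-\lambda\int U_z\Sigma+O^*(\ep^4\mathsf e)$, where $\Sigma=4m\sigma+|d\tilde z|^2-1$. By \eqref{eqs} and Bochner's formula,
\[\Delta_\gamma\Sigma=(4m\Lambda-4\lambda)V+\text{const}+O^*\big(\mathsf e\,(\ep/s)^2\big),\qquad4m\Lambda-4\lambda=-4\Lambda .\]
Let $\Delta^{-1}$ be the decaying Euclidean inverse on nonzero frequencies in $z$. Testing the last equation against $\Delta^{-1}U_z=O^*(\ep)$, we find, modulo $O^*(\ep^4\mathsf e)$,
\[\mathcal A=4\lambda\Lambda\int V\,\Delta^{-1}U_z=8\pi\ep\lambda\Lambda\sum_ac_a\,(\Delta^{-2}V_z)(p_a).\]
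On the axis, $\Delta^{-2}\big(K_0(|\varkappa|\rho)e^{i\varkappa z}\big)=e^{i\varkappa z}/(4\varkappa^4)$, by Fourier transform in $\R^2$. So \eqref{V} gives $(\Delta^{-2}V_z)(p_a)=\frac{\ep^3}{4d}\,\partial_a\mathcal F(x)$, and the proposition follows.
\end{proof}

\begin{lem}\label{l:min}
On $\{\sum x_a=0\}$, the function $\mathcal F$ has a nondegenerate local minimum at $0$.
\end{lem}

\begin{proof}
The function is $C^2$, and $0$ is critical by cyclic symmetry. With $\hat x(k)=\sum x_ae^{ika}$, the Hessian at $0$ is
\[\sum_{k\notin2\pi\Z}k^{-2}|\hat x(k)|^2-d|x|^2\sum_{0\ne k\in2\pi\Z}k^{-2}.\]
Since $\sum_{j\in\Z}(k+2\pi j)^{-2}=\frac1{4\sin^2(k/2)}\ge\frac14$, this is at least $(\frac14-\frac1{12})\,d|x|^2$.
\end{proof}

\section{Closing the cusps: proof of Theorem~\ref{thmA}}\label{s:proof}

\subsection{Solution modulo the obstructions}
For $g=g_0+h$ put $W=B_{g_0}h-\sum\hat q(h)\xi$, with one term for each cusp. The number $\hat q(h)$ is determined by
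\begin{equation}\label{orth}
\int\la W,P_g\zeta\ra_g\,d\mathrm{vol}_g=0 .
\end{equation}
We solve
\begin{equation}\label{main}
E(g)+\delta_g^*W=\sum\mu_a\Xi_a,\qquad h\perp\Xi_a ,
\end{equation}
where $a$ runs over the monopoles of all cusps. The left-hand side equals
\[E(g_0)+\tfrac12\widetilde Lh+\mathcal R(h)-\sum(\hat q-q)(h)\,\delta^*\xi .\]
On a ball $\|h\|_k\le\varrho\le\ep^{3/2}$, the map $h\mapsto\ell^2\mathcal R(h)$ vanishes at $0$ and has Lipschitz constant $O^*(\varrho)$ for $\|\cdot\|_{k-2}$, by \eqref{sobolev}. Since $|(P_g-P_{g_0})\zeta|\lesssim\sum_{j\le2}\ell^{j-2}|\nabla^jh|$, the function $\hat q-q$ has Lipschitz constant $O^*(\varrho/\ep)$. It multiplies an invariant tensor. By \eqref{error},
\[\|\ell^2E_{\rm core}\|_{k-2}\lesssim\ep^2,\qquad\|\ell^2E_{\rm thick}\|_{k-2}\lesssim\ep^{n/2+3/4}\le\ep^{9/4},\]
and both errors are invariant on the cores.

Take $\varrho=\ep^{2-\delta/2}$. By Proposition~\ref{p:inverse}, equation \eqref{main} is a fixed point problem for a contraction of ratio $O^*(\ep^{\delta/2})$. We obtain a smooth solution with $\|h\|_k\lesssim\ep^2$. It depends continuously on the parameters $x$, once the manifolds are identified by a continuous family of diffeomorphisms.

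In each cusp, let $h_1$ be the solution on $\mathcal N$ of the linear problem of Proposition~\ref{p:inverse} with $e=-2E_{\rm core}$. By uniqueness it is $H_0$-invariant. The group $U(m)$ acts on $H_0$-invariant tensors, so $h_1$ is also $U(m)$-invariant. Cutting it off near $r=r_\ep-2$ creates an error $O^*(\ep^{2+3/4})$ on $M$. Subtracting these tensors from $h$ and using Proposition~\ref{p:inverse} again, we find that $g_1=g_0+h_1$ satisfies
\begin{equation}\label{sym}
\ep^j|\nabla^j(g-g_1)|\lesssim\ep^{2+\delta}\quad\text{on }\Omega,\qquad j\le8 .
\end{equation}

The Bianchi identity applied to \eqref{main} gives $P_gW=2B_g\sum\mu_a\Xi_a$. Since $|E(g)|\lesssim\ep^2/\ell^2$, the operator $P_g$ is coercive on $H^1$ by \eqref{hardy}. Hence
\begin{equation}\label{W}
\|W\|_{H^1}\le C\big\|\textstyle\sum\mu_a\Xi_a\big\|_{L^2}.
\end{equation}
In particular, $g$ is Einstein as soon as $\mu=0$.

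\subsection{Balancing}
Fix a cusp. Put $m_a=\int^*\la\Xi_a,\nabla^2z\ra$, so that $1\lesssim m_a\lesssim1$, and $t_a=m_a\mu_a$. Pair \eqref{main} with $G\delta_g^*\zeta$. The left-hand side gives zero, by the Bianchi identity and \eqref{orth}. Hence
\begin{equation}\label{total}
\sum_a\big(1+O^*(\ep^2)\big)\,t_a=0 .
\end{equation}

Next pair \eqref{main} with $Gk_c$. On the support of $\Xi_a$ we have $U-c_aV=-c_aV_*+O(1)$, with gradient $O(1/\ep)$. Therefore, for a universal constant $\kappa_0\ne0$,
\[\int^*\la\Xi_a,Gk_c\ra=\kappa_0V_*m_a\big(c_a+O(1/V_*)\big).\]
Since $B_gk_c=O^*(1)$, the term $\delta^*W$ contributes $O^*(\ep^2|\mu|)$, by \eqref{W} and \eqref{hardy}. By \eqref{oneill}, the adjoint of the linearization of $GE$ at $\gov$ maps $k_c$ to a tensor of size $O^*(\ep^{-1})$. So by \eqref{sym}, replacing $g$ by $g_1$ in $\int^*\la GE(g),k_c\ra$ costs $O^*(\ep^{4+\delta})$. Proposition~\ref{p:force} now gives
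\begin{equation}\label{balance}
\kappa_0V_*\big(t\cdot c+O(|t|/V_*)\big)=\frac{2\pi(n-1)\Lambda^2}d\,\ep^4\,d\mathcal F_x(c)+O^*\big(\ep^4\mathsf e+\ep^{4+\delta}+\ep^2|\mu|\big).
\end{equation}

We know that $\mathsf e\lesssim1$. So \eqref{total} and \eqref{balance}, taken over all cusps, imply $|\mu|\lesssim\ep^4$. By \eqref{main}, \eqref{sym} and \eqref{W}, the quadratic mean of $E(g_1)$ on $\Omega$ is then $O^*(\ep^\delta)$. This tensor is invariant and $|\nabla E(g_1)|\lesssim\ep^{-1}$, so interpolation on the four-manifold $\mathcal O$ gives $\mathsf e\lesssim\ep^{\delta/3}$. Returning to \eqref{total} and \eqref{balance}, we obtain
\[t=\kappa_1\,\ep^4V_*^{-1}\big(\nabla\mathcal F(x)+o(1)\big),\]
uniformly in the parameters of all the cusps, where $\kappa_1\ne0$ depends only on $n$ and $d$.

By Lemma~\ref{l:min}, $\nabla\mathcal F(x)\cdot x>0$ on a small sphere in $\{\sum x_a=0\}$. Apply Brouwer's degree on the product, over the cusps, of the balls bounded by these spheres. We find parameters for which, in every cusp, the projection of $t$ to $\{\sum t_a=0\}$ vanishes. (There is nothing to choose when $d=1$.) By \eqref{total}, $t=0$. Thus $\mu=0$, and $g$ is an Einstein metric.

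\subsection{Convergence and holonomy}
By \eqref{sobolev}, $\ell^j|\nabla^jh|\lesssim\ep^2$ for $j\le8$. The convergence of the volumes follows, and elliptic regularity gives the convergence to $\gh$ in $C^\infty_{\rm loc}(X)$.

On the thick part, the curvature of $g$ is close to that of $\gh$. So the holonomy algebra is irreducible, of dimension at least $n^2$. The metric is not Ricci-flat. It is not locally symmetric either, since its curvature is large near the cores. By Berger's classification \cite[Chapter 10]{Bes}, the restricted holonomy group is $SO(2n)$ or $U(n)$.

Suppose it were $U(n)$ along a sequence with $\ep\to0$. In the limit, $\gn$ would be K\"ahler, with holonomy exactly $U(n)$. Its K\"ahler form would be unique up to sign and asymptotic to that of the cusp. It would therefore be invariant under $H$, $U(m)$ and $(z,\tau)\mapsto(-z,-\tau)$, and so equal to
\[c\,dr\wedge\eta+ab\,dz\wedge d\tau+f^2d\alpha .\]
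This form is closed only if $\partial_r(ab)=c$. But as $r\to0$ we have $\partial_r(ab)\sim V_0^{1/2}$ and $c\sim V_0^{-1/2}$. As $M$ is orientable, the holonomy group is $SO(2n)$. This proves Theorem~\ref{thmA}.\qed

\end{document}
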